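\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\calo}{\mathcal O}
\newcommand{\calc}{\mathcal C}
\newcommand{\calm}{\mathcal M}
\newcommand{\call}{\mathcal L}
\newcommand{\hB}{\hat B}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}

\title[Extremal discs and Fano orbifolds]{Extremal discs and entire curves in singular Fano orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

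\begin{document}

\begin{abstract}
Extremal discs in affine cones are used to prove a Runge theorem for orbifold curves in the smooth locus of an arbitrary klt Fano orbifold. Campana's conjecture on dense entire curves follows for projective manifolds fibred in abelian varieties over such an orbifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper constructs entire curves in the range where the hyperbolicity conjectures predict that they are abundant. The construction works on singular varieties and with prescribed tangencies, and it uses no rational curves.

The Green--Griffiths--Lang conjecture asserts that the entire curves on a variety of general type lie in a proper subvariety. B\'erczi and Kirwan \cite{bk} proved it for generic hypersurfaces of polynomial degree. Guo, Hou and Xie have since reached the optimal degree in the Kobayashi conjecture for almost every hypersurface of large dimension \cite{ghx1}, and have proved the Green--Griffiths--Lang conjecture for surfaces \cite{ghx2}; see also \cite{smt}. Campana \cite{c04,c11} proposed an exact boundary for this kind of degeneracy. A projective manifold is \emph{special} if it has no rational fibration whose orbifold base is positive-dimensional and of general type.

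\begin{conjecture}[\textbf{Campana, 2004}]\label{conj}
A projective manifold contains a Zariski dense entire curve if and only if it is special. In that case it contains an entire curve with dense image.
\end{conjecture}

Granting the abundance conjecture, a special manifold is a tower of fibrations whose fibres are Fano orbifolds or Calabi--Yau orbifolds. These pieces come from the minimal model program and are singular in general. To be lifted up the tower, a curve should be tangent to the boundary to prescribed orders and should avoid a set of codimension two.

Buzzard and Lu \cite{bl} treated elliptic surfaces, and Campana and Winkelmann \cite{cw} constructed dense entire curves in rationally connected manifolds. Runge approximation by curves is studied in \cite{af,bw}. In the rationally connected case the starting point is a supply of free rational curves. For the smooth locus of a klt Fano surface this supply is a deep theorem of Keel and McKernan \cite{km}. Its existence on Fano orbifolds was conjectured by Campana \cite{c11}; see \cite{clt} for consequences and examples. We prove the analytic statement directly, in every dimension.

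By a \emph{klt Fano orbifold} we mean a projective klt pair $(Y,\Delta)$ of positive dimension such that $\Delta=\sum(1-1/m_i)D_i$ with integers $m_i\ge2$, and $-(K_Y+\Delta)$ is ample. Let $B\subset Y$ be any Zariski closed set of codimension at least two which contains the singular points of $Y$ and of $\Supp\Delta$. An \emph{orbifold curve} is a holomorphic map $f$ from a disc or from $\CC$ to $Y\setminus B$, with image not contained in $\Supp\Delta$, such that each $f^*D_i$ is divisible by $m_i$.

\begin{theorem}[\textbf{Runge theorem for klt Fano orbifolds}]\label{mainA}
Every orbifold curve defined near a closed disc is a uniform limit, on that disc, of orbifold curves $\CC\to Y\setminus B$ with dense image.
\end{theorem}

Taking $\Delta=0$, the smooth locus of a klt Fano variety contains a dense entire curve. Taking $Y=\PP^k$, any simple normal crossing divisor $\sum D_i$ with $\sum(1-1/m_i)\deg D_i<k+1$ admits a dense entire curve which meets each $D_i$ only with multiplicities divisible by $m_i$.

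Let $\pi:X\dashrightarrow Y$ be a dominant rational map from a projective manifold to a normal projective variety, and resolve it on a smooth model of $X$. For a prime divisor $D\subset Y$, let $m_D$ be the least multiplicity of a component of $\pi^*D$ dominating $D$. This does not depend on the smooth model. We put $\Delta_\pi=\sum(1-1/m_D)D$.

\begin{theorem}[\textbf{Dense entire curves in abelian fibrations}]\label{mainB}
Suppose that the general fibre of $\pi$ is birational to an abelian variety and that $(Y,\Delta_\pi)$ is a klt Fano orbifold. Then $X$ contains an entire curve with dense image.
\end{theorem}

No condition is imposed on the variation of the fibres, on their degenerations or on the Kodaira dimension of $X$. These theorems fall short of Conjecture \ref{conj}. They do not address its degeneracy half, which contains the Green--Griffiths conjecture, and the method does not reach the Calabi--Yau pieces of the tower (Remark \ref{rem:cy}).

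The strategy is to choose an extremal disc and to compute its second variation along a holomorphic frame which is unitary on the boundary. We take this idea from the recent work on Kobayashi's canonical ampleness conjecture \cite{oai}; see also Qin and Tian \cite{qt}. Two further ingredients are needed.

The first is to work on the affine cone over $(Y,\Delta)$ and to minimise a Hardy norm of small exponent among discs with a prescribed jet of order $K$. We show that enlarging the disc by a factor $R$ costs at most $R^{CK}$ in this norm. For $R$ close to $1$, the Schwarz lemma then turns interpolation into approximation.

The second is a pair of barriers which keep the extremal disc away from the singular locus. A limit of discs can approach that locus without meeting it, through a singular inner factor, and this would obstruct its deformations. We control the factor by a Riesz potential and a Toeplitz determinant.

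In \S\ref{sec:hardy} we recall what is needed about Hardy spaces and introduce the determinant. The cone and its potentials are described in \S\ref{sec:cone}. The extremal disc is constructed in \S\ref{sec:extremal} and its frame is studied in \S\ref{sec:frame}. Theorems \ref{mainA} and \ref{mainB} are proved in \S\ref{sec:proofA} and \S\ref{sec:proofB}.

\section{Hardy spaces}\label{sec:hardy}

We refer to \cite{duren,helson} for the following facts. Let $\DD_r$ be the disc of radius $r$, let $\DD=\DD_1$, and let $\oint$ denote the mean over $\partial\DD$. A nonzero function in the Smirnov class $N^+$ is the product of an inner and an outer function. Every nonnegative function on $\partial\DD$ with integrable logarithm is the modulus of an outer function, which we normalise to be positive at $0$. A tuple $g$ in $N^+$ satisfies
\begin{equation}\label{poisson}
\log|g(z)|\le P[\log|g|](z),
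\end{equation}
where $P$ is the Poisson integral. By Beurling's theorem, an ideal of $H^\infty$ whose elements have no common inner factor is dense in $H^2$.

Let $g=(g_1,\dots,g_s)$ be a tuple in $N^+$ with $g(0)\ne0$, and let $\theta_g$ be the greatest common inner factor of its entries. Let
\[
T_k:(\CC[z]/z^k)^s\to\CC[z]/z^k,\qquad b\mapsto b\cdot g=\textstyle\sum b_ig_i,
\]
where the monomials are taken to be orthonormal. We put
\[
G(g)=\oint\log|g|,\qquad N(g)=-\log|\theta_g(0)|,\qquad F_k(g)=\frac1{2k}\log\det(T_kT_k^*).
\]

\begin{lemma}\label{toeplitz}
$F_k$ is a continuous plurisubharmonic function of the first $k$ Taylor coefficients of $g$, and
\[
\log|g(0)|\le F_k(g)\le G(g)-N(g).
\]
If $N(g)=0$ then $F_k(g)\to G(g)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The determinant is the sum of the squared moduli of the maximal minors of $T_k$, which gives the first claim. Multiplying $g$ by a scalar function $u$ adds $\log|u(0)|$ to $F_k$. So we may assume that $\theta_g=1$ and that $|g|=1$ on $\partial\DD$. Then $T_k$ is a contraction and $F_k\le0=G$.

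The ratio of the determinants for $k+1$ and for $k$ is $d_k^2$, where $d_k$ is the largest modulus of the coefficient of $z^k$ in $b\cdot g$, subject to $\|b\|_{H^2}\le1$ and $b\cdot g=O(z^k)$. Taking $b$ to be $z^k$ times a constant vector gives $d_k\ge|g(0)|$.

It remains to show that $d_k\to1$. Given $\eta>0$, choose $b_0\in(H^\infty)^s$ with $\|b_0\cdot g-1\|_2<\eta$. The space $\mathcal K=\{b\in(H^2)^s:b\cdot g=0\}$ contains the Koszul relations, so $\bigcup_kz^{-k}\mathcal K$ is dense in $\{b\in(L^2)^s:b\cdot g=0\}$. Hence the distance from $z^kb_0$ to $\mathcal K$ tends to $\|b_0\cdot g\|_2$, and $\liminf d_k\ge(1-\eta)/(1+\eta)$.
\end{proof}

\section{The cone and its potentials}\label{sec:cone}

\subsection{The anticanonical cone}
Put $L=-(K_Y+\Delta)$, $n=\dim Y+1\ge2$ and
\[
W=\Spec\bigoplus_{k\ge0}H^0(Y,\lfloor kL\rfloor).
\]
We use the following standard properties \cite{watanabe,kollar}. The variety $W$ is normal of dimension $n$, and $W\setminus\{0\}\to Y$ is a Seifert $\CC^*$-bundle with branch divisor $\Delta$. The canonical module of $W$ is $\bigoplus_kH^0(Y,\lfloor K_Y+\Delta+kL\rfloor)$, so it is freely generated by an $n$-form $\Omega$ of weight one. Since $(Y,\Delta)$ is a klt Fano pair, $W$ is klt, and therefore canonical.

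Let $\hB\subset W$ be the union of the vertex and the preimage of $B$. It has codimension at least two. We write $W^\circ=W\setminus\hB$.

Near a point of $Y\setminus B$ where $\Delta=(1-1/m)\{s=0\}$, the Seifert bundle is $\{u^m=vs,\ v\ne0\}$, with $u,v$ of weights $1,m$. Thus $W^\circ$ is smooth, and a curve in $W^\circ$ which does not lie over $\Supp\Delta$ projects to an orbifold curve. Conversely, the local lifts of an orbifold curve form a torsor under $\calo^*$, so an orbifold curve on a disc lifts to $W^\circ$. It is therefore enough to prove Theorem \ref{mainA} for maps to the manifold $W^\circ$.

\subsection{Two Monge--Amp\`ere inequalities}
Embed $W$ in an affine space by homogeneous generators $x_i$ of weights $w_i\ge1$. Let $d$ be a common multiple of the weights, and put
\[
\|x\|=\Big(\sum|x_i|^{2d/w_i}\Big)^{1/2d},\qquad \jp x=(1+\|x\|^{2d})^{1/2d}.
\]
We keep $|x|$ for the Euclidean norm. For $0<a<1/n$ let
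\[
h_0=\sum\jp x^{2a-2w_i}|dx_i|^2\le|dx|^2,\qquad \gamma=2-2an>0.
\]
We write $\Lev u$ for the Levi form of $u$. For a Hermitian form $h$ and a basis $v$ of a tangent space of $W^\circ$, we write $\det_h(v)$ for the Gram determinant. The functions $dx_{i_1}\wedge\dots\wedge dx_{i_n}/\Omega$ are regular on $W$, of weight $w_{i_1}+\dots+w_{i_n}-1$. So homogeneity gives
\begin{equation}\label{super}
\Lev\jp x^{2a}\le Ch_0,\qquad {\det}_{h_0}(v)\le C\jp x^{-\gamma}|\Omega(v)|^2 .
\end{equation}
The opposite inequality is where the klt hypothesis is used.

\begin{lemma}\label{sub}
If $a$ is small enough, there are nonzero homogeneous regular functions $\sigma_j$ on $W$ and constants $c,c'>0$ such that $\psi=c\sum|\sigma_j|^{2a/\deg\sigma_j}$ satisfies $\psi\le\frac12\jp x^{2a}$ and
\[
{\det}_{\Lev\psi}(v)\ge c'\jp x^{-\gamma}|\Omega(v)|^2\qquad\text{on }W^\circ\setminus\{\textstyle\prod\sigma_j=0\}.
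\]
\end{lemma}

\begin{proof}
Let $\tilde W\to W$ be an equivariant log resolution of $(W,\hB)$, obtained by blowing up a homogeneous ideal cosupported on $\hB$. It is covered by invariant affine charts, on each of which one homogeneous element generates the inverse image of the ideal. The coordinate ring of a chart is graded, and so is the ideal of each exceptional component.

Hence near each point of $\tilde W$ we can find homogeneous regular functions $\sigma_0,\dots,\sigma_n$ on $W$, of positive degrees, with the following properties. The quotients $z_i=\sigma_i/\sigma_0$ are regular and have independent differentials. Each exceptional component through the point is one of the divisors $z_i=0$, and $\sigma_0$ is a unit times a monomial in the $z_i$.

Finitely many such neighbourhoods cover the preimage of $\{\|x\|=1\}$, and we use all the resulting functions. Since $\Lev|\sigma|^{2\epsilon}=\epsilon^2|\sigma|^{2\epsilon}|d\sigma/\sigma|^2$, on each neighbourhood
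\[
\Lev\psi\ge c''|z_1\cdots z_n|^{Ca}\sum|dz_i/z_i|^2,
\]
with $C$ independent of $a$. If $nCa\le2$, the determinant in the coordinates $z_i$ is bounded below. The pull-back of $\Omega$ is holomorphic because $W$ is canonical. This proves the inequality on $\{\|x\|=1\}$. Homogeneity gives it everywhere, with $\|x\|^{-\gamma}\ge\jp x^{-\gamma}$. Finally we take $c$ small.
\end{proof}

We fix $a$ and $\psi$, and write $|v|_\psi^2=\Lev\psi(v)$.

\subsection{The Riesz potential of $\hB$}
Let $I$ be a tuple of polynomials generating the ideal of $\hB$. Let $\mu$ be the sum of the volume measures of the components of $\hB$, multiplied by $(1+|y|)^{-2n}$. This is a finite measure. Put $\alpha=2n-3$ and
\[
\rho(x)=\int|x-y|^{-\alpha}d\mu(y),\qquad H(x)=\frac\alpha4\int|x-y|^{-\alpha-2}d\mu(y).
\]
The Levi form of $|x|^{-\alpha}$ at a unit vector $v$ is
\[
\frac\alpha2|x|^{-\alpha-2}\Big(-1+\big(\frac\alpha2+1\big)\frac{|(v,x)|^2}{|x|^2}\Big).
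\]
So for Euclidean orthonormal vectors $v_1,\dots,v_n$ we have, off $\hB$,
\begin{equation}\label{riesz}
\Lev\rho\le\alpha H|dx|^2,\qquad \sum_{i=1}^n\Lev\rho(v_i)\le-H .
\end{equation}
Since $\dim\hB\le n-2$, Lelong's lower bound for volumes gives $\rho(x)\ge c(1+|x|)^{-2n}/\dist(x,\hB)$ when this distance is at most $1$. The \L ojasiewicz inequality for $I$ then yields
\begin{equation}\label{loj}
\big|\log|I|\big|\le C\log(2+\rho)+C\log\jp x .
\end{equation}

Finally, we fix polynomial vector fields $X_1,\dots,X_t$ which are tangent to $W$, have coefficients in the ideal of $\hB$, and span the tangent bundle of $W^\circ$.

\section{Extremal discs}\label{sec:extremal}

This section and the next prove the following estimate.

\begin{proposition}[\textbf{Extension estimate}]\label{extension}
There is a constant $C_0$, depending only on the data of \S\ref{sec:cone}, with the following property. Let $f_0$ be a holomorphic map from a neighbourhood of $\overline\DD$ to $W^\circ$ with $\prod\sigma_j(f_0(0))\ne0$. Let $R>1$ and $K\ge4$. Then there are $\lambda\in\CC$ with $\sqrt R<|\lambda|\le R$ and a map $f:\DD\to W^\circ$ of class $N^+$ such that
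\[
f(z)=f_0(\lambda z)+O(z^K),\qquad \oint\jp f^{2a}\le4R^{C_0K}\oint\jp{f_0}^{2a}.
\]
\end{proposition}

\subsection{The functional}
Put $\Lambda=C_0K$. Let $\calc$ be the set of pairs $(\lambda,f)$ such that $0<|\lambda|\le R$, the map $f:\DD\to W^\circ$ is of class $N^+$, $N(I\circ f)=0$, and $f(z)=f_0(\lambda z)+O(z^K)$. It contains $(1,f_0)$.

Let $\nu$ be the normalised area measure on the annulus $\Sigma=\{e^{-4/K}<|z|<e^{-1/K}\}$, and put
\[
A(f)=\oint\jp f^{2a}-\int_\Sigma\psi(f)\,d\nu .
\]
By \eqref{poisson} and Lemma \ref{sub},
\[
\tfrac12\le\tfrac12\oint\jp f^{2a}\le A(f)\le\oint\jp f^{2a}.
\]
Let $m$ be the infimum of $|\lambda|^{-\Lambda}A(f)$ on $\calc$, so that $0<m\le A(f_0)$. Call a pair \emph{nearly minimal} if $|\lambda|^{-\Lambda}A(f)\le2m$. On such pairs $|\lambda|$ is bounded below and $\oint\jp f^{2a}\le A_1:=4mR^\Lambda$.

A nearly minimal pair with $|\lambda|>\sqrt R$ satisfies the proposition. We therefore assume that
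\begin{equation}\label{assume}
|\lambda|\le\sqrt R\quad\text{for every nearly minimal pair,}
\end{equation}
and we shall deduce an upper bound for $C_0$.

\subsection{The barriers}
For $\epsilon_1>0$ let $E$ be the set where $\epsilon_1H|dx|^2\le h_0$ fails. We choose $\epsilon_1$ so small that
\begin{equation}\label{rare}
\oint\mathbf 1_E(g)\log\jp g\le1/K
\end{equation}
for every $g$ in $N^+$ with $g(0)=f_0(0)$ and $\oint\jp g^{2a}\le A_1$. To see that this is possible, note that $\oint\log|I\circ g|\ge\log|I(f_0(0))|$. Hence the boundary values of these maps lie, off a set of arbitrarily small measure, in a fixed compact set disjoint from $\hB$. That compact set misses $E$ when $\epsilon_1$ is small, and \eqref{rare} follows from the Cauchy--Schwarz inequality.

Replacing $(\lambda,f)$ by $(r\lambda,f(r\,\cdot))$, with $r<1$ close to $1$, changes $A$ arbitrarily little and makes $\oint\rho(f)$ finite. So we may also assume that $|\lambda|^{-\Lambda}(A(f)+\epsilon_1\oint\rho(f))<1.1\,m$ for some pair.

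From now on $G(f)$ and $F_k(f)$ stand for $G(I\circ f)$ and $F_k(I\circ f)$. By Lemma \ref{toeplitz} they lie between $\log|I(f_0(0))|$ and $CA(f)$. So we can fix $\epsilon_2>0$ such that $\epsilon_2|G|$ and $\epsilon_2|F_k|$ are at most $A/20$ on $\calc$, for all $k$.

Let $\iota(x)=e^{-|x|^2}(1,x)$ and $D(f,g)=\oint|\iota(f)-\iota(g)|^2$.

\begin{lemma}\label{limit}
There are an integer $k$, numbers $\kappa_i>0$ with $\sum\kappa_i\le1$, and nearly minimal pairs $(\lambda_j,f_j)$ with the following properties.
\begin{enumerate}[(i)]
\item The pairs form a minimising sequence on $\calc$ for $|\lambda|^{-\Lambda}\Phi$, where
\[
\Phi(g)=A(g)+\epsilon_1\oint\rho(g)-\epsilon_2F_k(g)+\sum_i\kappa_iD(g,f_i).
\]
\item The $\lambda_j$ converge, and the $f_j$ converge to a map $f:\DD\to W$ of class $N^+$, locally uniformly in $\DD$ and in measure on $\partial\DD$. Moreover $\log|I\circ f_j|$ and $\log\jp{f_j}$ converge in $L^1(\partial\DD)$.
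\item $N(I\circ f)\le1/(2K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m'$ be the infimum of $|\lambda|^{-\Lambda}(A+\epsilon_1\oint\rho-\epsilon_2G)$ on $\calc$, and let $\eta>0$ be small. By Lemma \ref{toeplitz} we can choose $k$ so that the infimum is less than $m'+\eta$ when $G$ is replaced by $F_k$.

We now follow Borwein and Preiss \cite{bp}. Put $\kappa_i=\kappa2^{-i^2}$, with $\kappa$ so small that the last sum in $\Phi$ raises the infimum by less than $\eta$. Let $\Psi_j$ be $|\lambda|^{-\Lambda}\Phi$ with that sum restricted to $i<j$. Choose $(\lambda_j,f_j)$ inductively to minimise $\Psi_j$ up to $\kappa_{j+1}$. For small $\eta$ and $\kappa$ these pairs are nearly minimal, because $\Phi\ge\frac{19}{20}A$, and (i) holds.

For $l>j$ we have
\[
\Psi_{j+1}(\lambda_l,f_l)\le\Psi_l(\lambda_l,f_l)\le\Psi_l(\lambda_j,f_j)+\kappa_{l+1}\le\inf\Psi_j+O(\kappa_{j+1}).
\]
Hence $D(f_l,f_j)=O(\kappa_{j+1}/\kappa_j)$, which tends to $0$. The $f_j$ are bounded in some $H^p$, so they converge in measure on $\partial\DD$, and therefore in $H^{p/2}$. The integrals $\oint\rho(f_j)$ are bounded, so by \eqref{loj} the functions $\log|I\circ f_j|$ are uniformly integrable. So are the functions $\log\jp{f_j}$. After passing to a subsequence, without changing $\Phi$, we obtain (ii).

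For large $j$,
\[
m'+|\lambda_j|^{-\Lambda}\epsilon_2(G-F_k)(f_j)\le|\lambda_j|^{-\Lambda}\Phi(f_j)\le m'+3\eta .
\]
By (ii) we can pass to the limit. Lemma \ref{toeplitz} then gives $N(I\circ f)\le(G-F_k)(f)\le3\eta R^\Lambda/\epsilon_2$, which proves (iii) for small $\eta$.
\end{proof}

We call $f$ the \emph{extremal disc} and put $\Phi_*=\lim\Phi(f_j)>0$. By Fatou's lemma $\Phi(f)$ is finite, $A(f)\le2\Phi_*$, and \eqref{rare} holds for $f$. The disc $f$ need not belong to $\calc$.

\subsection{Variations}
Fix a large integer $M$. For $g=f$ or $g=f_j$, let $o_g$ be the outer function with boundary modulus $(|I\circ g|\jp g^{-M})^M$. By Lemma \ref{limit}(ii), $o_{f_j}\to o_f$ locally uniformly and in measure on $\partial\DD$. For $\beta$ in a small ball of $(H^\infty)^t$ put
\[
g^\beta=\exp(o_g\beta_1X_1)\circ\dots\circ\exp(o_g\beta_tX_t)(g),\qquad V_\beta=o_f\sum_i\beta_iX_i(f).
\]
By \eqref{poisson} we have $|o_g|\le C\jp g^{-M^2/2}$ throughout $\DD$. Hence the flows exist, $g^\beta-g$ is bounded, and $|I\circ g^\beta|$ is comparable with $|I\circ g|$ on $\DD$. In particular $f_j^\beta$ takes values in $W^\circ$ and $N(I\circ f_j^\beta)=0$.

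On $\partial\DD$, the displacement $g^\beta-g$ and its derivatives in $\beta$ are $O(\jp g^{-M}\min(1,\dist(g,\hB))^M)$. So the boundary integrands in $\Phi(g^\beta)$ have uniformly bounded derivatives in $\beta$ of orders $1$, $2$ and $3$. Put $\Xi(\beta)=\Phi(f^\beta)-\Phi(f)$. Bounded convergence gives
\begin{equation}\label{transfer}
\Phi(f_j^{\beta_j})-\Phi(f_j)\to\Xi(\beta)\qquad\text{if }\beta_j\to\beta\text{ in }(H^\infty)^t.
\end{equation}

Let $h$ be the Hermitian form equal to $|dx|^2$ on $E$ and to $h_0$ elsewhere. Off $E$ we have $\epsilon_1\Lev\rho\le\alpha h$. The Levi forms of the other boundary integrands are everywhere at most $Ch_0\le Ch$. For a suitable $C_1$, depending only on the data of \S\ref{sec:cone}, we put
\[
\call(V)=\oint\Big(C_1|V|_h^2+\epsilon_1\mathbf 1_E(f)\Lev\rho(V)\Big)-\int_\Sigma|V|_\psi^2\,d\nu .
\]
If $\tau\mapsto\beta(\tau)$ is holomorphic and $\beta(0)=0$, then
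\begin{equation}\label{mean}
\limsup_{r\to0}r^{-2}\av_{|\tau|=r}\Xi(\beta(\tau))\le\call(V_{\beta'(0)}),
\end{equation}
where $\av$ denotes the average. Indeed, the boundary terms are given by Taylor's formula, and the term $-\epsilon_2F_k$ is superharmonic in $\tau$. For the integral over $\Sigma$ we use Fatou's lemma: $\psi$ is plurisubharmonic, and it is smooth near $f(z)$ for almost every $z$ because $\prod\sigma_j(f(0))\ne0$.

\begin{lemma}\label{second}
\begin{enumerate}[(i)]
\item $\call(z^KV_\beta)\ge0$ for every $\beta\in(H^\infty)^t$.
\item Let $S\subset(H^\infty)^t$ be a subspace such that $\beta\mapsto V_\beta\bmod z^K$ is an isomorphism from $S$ onto the space of sections of $f^*TW$ modulo $z^K$. Let $\beta\in S$ be defined by $V_\beta=zf'+O(z^K)$. Then $\call(V_\beta)\ge\Lambda^2\Phi_*/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the pairs $(\lambda_j,f_j^{\tau z^K\beta})$ belong to $\calc$. So $\Xi(\tau z^K\beta)\ge0$ by \eqref{transfer}, and we apply \eqref{mean}.

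For (ii), the map $\beta\mapsto f^\beta\bmod z^K$ is a local biholomorphism from $S$ to the manifold of jets of curves in $W^\circ$. The corresponding maps for the $f_j$ converge to it. So for small $\tau$ there are $\beta_j(\tau)\in S$ such that
\[
f_j^{\beta_j(\tau)}(z)=f_j(e^\tau z)+O(z^K),
\]
and they converge to a holomorphic curve $\beta(\tau)$ with $\beta(0)=0$ and $\beta'(0)=\beta$. By \eqref{assume} the pairs $(e^\tau\lambda_j,f_j^{\beta_j(\tau)})$ belong to $\calc$. Hence $\Phi_*+\Xi(\beta(\tau))\ge e^{\Lambda\operatorname{Re}\tau}\Phi_*$. The average of $e^{\Lambda\operatorname{Re}\tau}$ over $|\tau|=r$ is $1+\Lambda^2r^2/4+O(r^4)$, and we apply \eqref{mean} again.
\end{proof}

\section{The frame of an extremal disc}\label{sec:frame}

In this section the constants $c,C$ depend only on the data of \S\ref{sec:cone}. In particular they are independent of $f_0$, $R$, $K$ and $C_0$.

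\subsection{Construction of the frame}
Let $\calm$ be the $H^\infty$-module of all the fields $V_\beta$.

\begin{lemma}\label{frame}
There are vector fields $e=(e_1,\dots,e_n)$ along $f$, of class $N^+$, such that:
\begin{enumerate}[(i)]
\item almost everywhere on $\partial\DD$ they form an $h$-orthonormal basis of $f^*TW$;
\item on $|z|<e^{-1/(2K)}$ the map $f$ takes values in $W^\circ$ and $e$ is a frame of $f^*TW$;
\item there are $b_l\in H^\infty$ with $|b_l|\le1$, $b_l\to1$ in $H^2$ and $b_le_i\in\calm$ for all $i$;
\item $\det_{\Lev\psi}(e)\ge c$ almost everywhere on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline\calm$ be the closure of $\calm$ for the norm $(\oint|V|_h^2)^{1/2}$. Since $h\ge\jp x^{-C}|dx|^2$, multiplication by a fixed outer function maps $\overline\calm$ continuously into a space of vector-valued $H^2$ functions. Thus $\overline\calm\subset N^+$ and $\bigcap_kz^k\overline\calm=0$. By the Wold decomposition, $\overline\calm=\bigoplus_iH^2e_i$, where the $z^ke_i$ are orthonormal. This says that the $e_i$ are pointwise orthonormal on $\partial\DD$. They span the same spaces as the $X_i(f)$, which proves (i).

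Let $\theta=\theta_{I\circ f}$. By Lemma \ref{limit}(iii), $\theta$ has no zeros in $|z|<e^{-1/(2K)}$. So $f$ avoids $\hB$ there, and (ii) follows because the $X_i(f)$ span the tangent space. Harnack's inequality on the same disc gives
\begin{equation}\label{harnack}
-\log|\theta|\le CK\,N(I\circ f)\le C\qquad\text{on }\Sigma .
\end{equation}

For a set $J$ of $n$ indices write $o_fX_J(f)=eU_J$. The matrix $U_J$ has entries in $H^\infty$, since the left side is bounded. Put $u_J=\det U_J$. By Cramer's rule $u_Je_i\in\calm$. Each $e_i$ is a limit of elements of $\calm$, so by the Cauchy--Binet formula $1$ is a limit in $H^{2/n}$ of elements of the ideal generated by the $u_J$. Hence the $u_J$ have no common inner factor, and their ideal contains a sequence $b'_l\to1$ in $H^2$. Multiplying $b_l'$ by the outer function with modulus $\min(1,1/|b_l'|)$ proves (iii).

The regular functions $\Omega(X_J)$ have no common zero on $W^\circ$. By the Nullstellensatz, their ideal contains a power of the ideal of $\hB$, say the $s$th. So the greatest common inner factor of the functions $\Omega(X_J)\circ f$ divides $\theta^s$. Since $o_f^n\,\Omega(X_J)\circ f=u_J\,\Omega(e)$ for every $J$, it follows that $\theta^s/\Omega(e)\in N^+$.

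On $\partial\DD$, property (i) and \eqref{super} give
\[
\log|\Omega(e)|^2\ge\gamma\log\jp f-C\mathbf 1_E(f)\log\jp f-C .
\]
We apply \eqref{poisson} to $\theta^s/\Omega(e)$. The Poisson kernel is at most $CK$ on $\Sigma$, so \eqref{rare} and \eqref{harnack} give
\[
\log|\Omega(e)|^2\ge\gamma P[\log\jp f]-C\ge\gamma\log\jp f-C\qquad\text{on }\Sigma .
\]
The last step uses $\gamma>0$. Now (iv) follows from Lemma \ref{sub}.
\end{proof}

\subsection{Stability}
Write $|e|_\psi^2=\sum|e_i|_\psi^2$, and let $q$ be a polynomial. We apply Lemma \ref{second}(i) to the fields $qb_le_i$ and sum over $i$. Where $f$ lies in $E$ the frame is Euclidean orthonormal, so \eqref{riesz} applies. Also $|z^K|\ge e^{-4}$ on $\Sigma$. Letting $l\to\infty$, Fatou's lemma gives
\begin{equation}\label{stability}
\int_\Sigma|q|^2|e|_\psi^2\,d\nu+\epsilon_1\oint(\mathbf 1_EH)(f)\,|q|^2\le C\oint|q|^2 .
\end{equation}

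By Lemma \ref{frame}(ii) we can write $zf'=\sum p_ie_i$, where $p=(p_1,\dots,p_n)$ is holomorphic on $|z|<e^{-1/(2K)}$. Let $p_{<K}$ be its Taylor polynomial of degree $K-1$.

\begin{lemma}\label{bernstein}
$\oint|p_{<K}|^2\le CK^2\Phi_*$.
\end{lemma}

\begin{proof}
For $|\zeta|=e^{-2/K}$, let $Q_\zeta\subset Q'_\zeta\subset\Sigma$ be the discs with centre $\zeta$ and radii $1/(10K)$ and $1/(5K)$. The polynomial $q=K^{-1}\sum_{k<K}(z/\zeta)^k$ satisfies $|q|\ge\frac12$ on $Q_\zeta$ and $\oint|q|^2\le C/K$. Since $\nu(Q_\zeta)\ge c/K$, inequality \eqref{stability} gives $\av_{Q_\zeta}|e|_\psi^2\le C$.

By Lemma \ref{frame}(iv) and Cramer's rule, $|p|\le C|e|_\psi^{n-1}|f'|_\psi$ almost everywhere on $\Sigma$. The function $\log|p|$ is subharmonic, so Jensen's inequality yields
\[
|p(\zeta)|^2\le\exp\av_{Q_\zeta}\log|p|^2\le C\av_{Q_\zeta}|f'|_\psi^2 .
\]
The function $\psi\circ f$ is nonnegative and subharmonic, and its Laplacian is at least $4|f'|_\psi^2$. Testing it against a cut-off function gives
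\[
\av_{Q_\zeta}|f'|_\psi^2\le CK^2\av_{Q'_\zeta}\psi(f).
\]
Averaging over $\zeta$, we obtain
\[
\av_{|\zeta|=e^{-2/K}}|p(\zeta)|^2\le CK^2\int_\Sigma\psi(f)\,d\nu\le CK^2A(f)\le CK^2\Phi_* .
\]
By Parseval's identity, $\oint|p_{<K}|^2$ is at most $e^4$ times the left side.
\end{proof}

\subsection{Proof of Proposition \ref{extension}}
Take $l$ so large that $b_l(0)\ne0$. The fields $b_lz^ke_i$ with $0\le k<K$ lie in $\calm$ and form a basis of the sections of $f^*TW$ modulo $z^K$. They therefore determine a space $S$ as in Lemma \ref{second}(ii). The field in that lemma is $V=b_l\sum q_ie_i$, where $q=(p/b_l)_{<K}$. Using the first inequality of \eqref{riesz}, and then \eqref{stability} for each $q_i$, we find
\[
\tfrac14\Lambda^2\Phi_*\le\call(V)\le\oint\big(C_1+\alpha\epsilon_1(\mathbf 1_EH)(f)\big)|q|^2\le C\oint|q|^2 .
\]
As $l\to\infty$ we have $q\to p_{<K}$. So Lemma \ref{bernstein} gives $\Lambda\le C_2K$, where $C_2$ depends only on the data of \S\ref{sec:cone}. If $C_0>C_2$ this is a contradiction. Hence \eqref{assume} fails, and the proposition is proved. \qed

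\begin{remark}\label{rem:cy}
The cone over a Calabi--Yau orbifold is only log canonical, and its volume form has weight zero. Then $\gamma=-2an$ is negative and the proof of Lemma \ref{frame}(iv) breaks down.
\end{remark}

\section{Proof of Theorem \ref{mainA}}\label{sec:proofA}

As explained in \S\ref{sec:cone}, it is enough to treat maps to $W^\circ$.

\begin{lemma}\label{runge}
Let $0<r<r'<r''$ and let $f_0$ be a holomorphic map from a neighbourhood of $\overline\DD_{r'}$ to $W^\circ$. Then $f_0$ is a uniform limit on $\overline\DD_r$ of holomorphic maps from neighbourhoods of $\overline\DD_{r''}$ to $W^\circ$.
\end{lemma}

\begin{proof}
We may take $r'=1$. After composing with short flows of the $X_i$, we may assume that $\prod\sigma_j(f_0(0))\ne0$.

Let $(\lambda,f)$ be given by Proposition \ref{extension}, and put $g(z)=f(z/\lambda)$. This map is defined near $\overline\DD_{\sqrt R}$, and $g=f_0+O(z^K)$. Subharmonicity of $\jp g^{2a}$ gives $\sup_\DD|g|\le C(f_0,R)R^{C_3K}$, where $C_3=C_0\max_i w_i/(2a)$. By the Schwarz lemma,
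\[
\sup_{\DD_r}|g-f_0|\le C'(f_0,R)\,(R^{C_3}r)^K .
\]
Fix $R>1$ with $R^{C_3}r<1$. Then the right side tends to $0$ as $K\to\infty$.

The number $R$ does not depend on $f_0$. We can therefore rescale $\DD_{\sqrt R}$ to the unit disc and repeat the argument with the same $R$, since rescaling only shrinks $\DD_r$. After finitely many steps the radius exceeds $r''$.
\end{proof}

The approximating maps can also be made to meet any given nonempty open set $U\subset W^\circ$. Extend $f_0$ continuously along the segment $[r',r'+1]$ so that the endpoint is mapped into $U$. By Mergelyan's theorem for maps to complex manifolds \cite{ffw}, this extension is a uniform limit of maps holomorphic near $\overline\DD_{r'}\cup[r',r'+1]$. Choose one of them, and compose it with the normalised Riemann map from $\DD_{r'}$ onto a thin simply connected neighbourhood of that set. By Carath\'eodory's kernel theorem the Riemann map is close to the identity on $\overline\DD_r$. So the composite is close to $f_0$ on $\overline\DD_r$, and it maps some point of $\DD_{r'}$ into $U$. We then apply Lemma \ref{runge} on a disc which contains both that point and $\overline\DD_r$.

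Now let $U$ run through a countable base of open sets while the radii tend to infinity. At each step we take the error so small that the earlier closed discs stay at a positive distance from $\hB$ and the earlier marked points stay in their open sets. The limit is an entire curve in $W^\circ$ with dense image, as close as we wish to $f_0$ on $\overline\DD_r$. Its projection to $Y\setminus B$ is the required orbifold curve. \qed

\begin{remark}\label{tails}
Since $\dim W\ge2$, the image of a compact disc is nowhere dense in $W^\circ$. So the orbifold curve just constructed has dense image on the complement of any compact subset of $\CC$.
\end{remark}

\section{Proof of Theorem \ref{mainB}}\label{sec:proofB}

The gluing argument below is the classical one for analytic Tate--Shafarevich groups; compare \cite{bl} for elliptic surfaces.

The existence of a dense entire curve is a birational invariant of projective varieties. So we may assume that $\pi:X\to Y$ is a morphism which, over a smooth affine open set $Y^\circ$, is a torsor under an abelian scheme. Shrinking $Y^\circ$, we choose a basis $\xi_1,\dots,\xi_r$ of the invariant vertical vector fields over it.

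Choose $B$ to contain the singular points of $Y$ and of the divisor $Y\setminus Y^\circ$. By generic smoothness we can also arrange the following. If $D$ is a component of $Y\setminus Y^\circ$, then each point of $D\setminus B$ has a preimage near which $\pi$ is given in local coordinates by
\[
(u,y,y')\mapsto(u^{m_D},y),
\]
with $D$ defined by the first coordinate of the target.

Let $g:\CC\to Y\setminus B$ be a dense orbifold curve for $\Delta_\pi$, as in Remark \ref{tails}. The set $Z=g^{-1}(Y\setminus Y^\circ)$ is discrete. Since $g^*D$ is divisible by $m_D$, the curve $g$ lifts to $X$ near every point of $\CC$.

The fields $\xi_i$ have poles of finite order over $Y\setminus Y^\circ$. Let $\chi$ be an entire function which vanishes exactly on $Z$, to sufficiently high order at each point. Then the fields $\chi\xi_i$ are holomorphic and vertical on $\CC\times_YX$. They are complete because $\pi$ is proper. So the sheaf $\calo_\CC^r$ acts on the local lifts of $g$, a section $v$ acting by $\exp(\chi\sum v_i\xi_i)$.

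Over $\CC\setminus Z$ this action is locally transitive, and its kernel is a local system of lattices. Let $\Gamma\subset\calo_\CC^r$ be the extension of this local system by zero. Cover $\CC$ by open sets which carry lifts of $g$, so that each point of $Z$ lies in only one of them. The differences of the lifts form a cocycle with values in $\calo^r_\CC/\Gamma$.

We have $H^1(\CC,\calo_\CC^r)=0$. Also $H^2(\CC,\Gamma)=0$, because a sheaf on a Stein manifold which is constructible for a complex analytic stratification has no cohomology above the complex dimension \cite[Theorem 10.3.8]{ks}. Hence $H^1(\CC,\calo_\CC^r/\Gamma)=0$, and the local lifts can be modified so that they glue to a lift $\tilde g:\CC\to X$.

Finally let $U_1,U_2,\dots$ be a base of open sets of $X$. By Remark \ref{tails} there are distinct points $t_j\in\CC\setminus Z$, tending to infinity, with $g(t_j)\in\pi(U_j)$. The action is transitive on the fibre over $g(t_j)$, so some $v_j\in\CC^r$ moves $\tilde g(t_j)$ into $U_j$. Choose an entire map $v:\CC\to\CC^r$ with $v(t_j)=v_j$ for all $j$. Acting on $\tilde g$ by $v$ gives an entire curve which meets every $U_j$. \qed

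\end{document}
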